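\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Fil}{Fil}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Transcendence of hypergeometric values at all algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the algebraic points at which a Gauss hypergeometric function with rational parameters takes an algebraic value. We prove that there are no such points besides $0$ and possibly $1$, unless the differential equation is reducible or the parameters lie, modulo integers, in a fixed finite union of lines and points. Some lines do occur. The proof shows that a single algebraic value imposes a rigid pattern of vanishing Hasse invariants along a whole translate of a subtorus, and that only finitely many translates can carry such a pattern.
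\end{abstract}
\maketitle

\section{Introduction}
Let $a,b,c$ be rational numbers with $c\notin\Z_{\leq0}$, and let $F(a,b;c;z)$ be the Gauss hypergeometric function. By its \emph{exceptional set} we mean the set of algebraic $z\neq0,1$ at which some branch of $F$ has an algebraic value. The problem of determining this set goes back to Siegel's work on $G$-functions. One would like to say that the set is empty, but Beukers and Wolfart \cite{BW} found identities such as
\begin{equation}\label{eq:BW}
F\left(\tfrac1{12},\tfrac5{12};\tfrac12;\tfrac{1323}{1331}\right)=\tfrac34\sqrt[4]{11}.
\end{equation}

Wolfart \cite{Wolfart} related the exceptional set to complex multiplication. Cohen and W\"ustholz \cite{CW} reduced its finiteness, for non-arithmetic monodromy groups, to a case of the Andr\'e--Oort conjecture, and this case was proved by Edixhoven and Yafaev \cite{EY}. For some arithmetic groups the set has been determined \cite{Archinard,Bhatt}. These results treat one triple $(a,b,c)$ at a time. They leave open whether the exceptional set of a typical triple is empty, and even whether a typical $F(a,b;c;z)$ is transcendental at one given algebraic point.

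We answer both questions. Call $(a,b,c)$ \emph{irreducible} if none of $a,b,c-a,c-b$ is an integer; this is the condition for the hypergeometric equation to be irreducible. A \emph{rational line} in $(\R/\Z)^3$ is the image of an affine line defined over $\Q$.

\begin{theorem}\label{thm:main}
There is a finite union $\Sigma\subset(\R/\Z)^3$ of rational lines and points with the following property. Let $(a,b,c)\in\Q^3$ be irreducible, with $c\notin\Z_{\leq0}$ and with image outside $\Sigma$. Then every branch of $F(a,b;c;z)$ takes a transcendental value at every algebraic number $z\neq0,1$.
\end{theorem}

Thus among the $n^3$ classes with denominator dividing $n$, only $O(n)$ irreducible ones contain a triple with non-empty exceptional set. The lines cannot be dispensed with, even if one discards the algebraic functions. Indeed, among the ``strange evaluations'' studied in \cite{GS,Ebisu} one finds
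\begin{equation}\label{eq:strange}
F\left(a,1-2a;\tfrac23;\tfrac89\right)=2\cdot3^{-a}\sin\left(\left(\tfrac56-a\right)\pi\right).
\end{equation}

As in Wolfart's work, an algebraic value forces a certain abelian variety $A_z$ to contain a factor of a Fermat Jacobian. What we prove is that this does not happen (Theorem \ref{thm:split}). The difficulty is that nothing is bounded: the dimension of $A_z$ grows with the denominator $n$ of $(a,b,c)$, and we know nothing about the degree or height of $z$, or about the degree of the isogeny.

Our main tool is reduction modulo one prime $\ell$, of size a power of $\log n$. The splitting of $A_z$ determines the valuations of its partial Hasse invariants in terms of the base $\ell$ digits of the multiples of $(a,b,c)$. On the other hand, all of these invariants are functions of the single parameter $z$. Comparing the two descriptions shows that $z$ has good reduction and tells us exactly which invariants vanish. In section \ref{sec:rigidity} we deduce three combinatorial rules, valid on a translate of a subtorus and no longer involving $z$. In section \ref{sec:excluding} we show that only finitely many translates obey them.

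Following Frobenius along the digits of equidistributed multiples is an idea of Ferrero and Washington \cite{FW}. Dolce and Tropeano \cite{DT} recently used Frobenius orbits of characters, also at small primes, to bound Mordell--Weil ranks in abelian towers. Our treatment of ramification is in the spirit of Coleman's work on torsion points of curves \cite{Coleman}.

We have not listed the components of $\Sigma$, and we do not determine the exceptional sets for parameters in $\Sigma$.

\section{Background on hypergeometric abelian varieties}\label{sec:av}
Let $\T=\{x\in(\R/\Z)^4: x_0+x_1+x_2+x_3=0\}$. We identify $(\R/\Z)^3$ with $\T$ by
$$(a,b,c)\longmapsto(b,\ c-b,\ -a,\ a-c).$$
Write $\fr{\cdot}$ for the fractional part. If all $x_i$ and $x_0+x_1$ are non-zero, put $h'(x)=1$ if $\fr{x_0}+\fr{x_1}<1$, and $h'(x)=0$ otherwise. Define $h''(x)$ in the same way from $x_2,x_3$, and set
$$\eps(x)=h'(x)-h''(x)\in\{0,\pm1\}.$$
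Then $h'+h''=3-\sum\fr{x_i}$ and $\eps(-x)=-\eps(x)$. We call $x$ \emph{definite} if $\eps(x)=0$, and otherwise \emph{indefinite} of \emph{sign} $\eps(x)$.

Let $s\in\T$ have order $n$, with all $s_i\neq0$, and put $n_i=n\fr{s_i}$. For $z\neq0,1$ let $X_z$ be the smooth projective model of
$$y^n=x^{n_0}(1-x)^{n_1}(1-zx)^{n_2}.$$
Let $A_z$ be the part of its Jacobian on which $\mu_n$ acts through primitive characters. Then $H_1(A_z,\Q)$ has dimension $2$ over $E=\Q(\zeta_n)$. We have $H^1_{dR}(A_z)=\bigoplus H_j$, where $j\in(\Z/n)^\times$ and $H_j$ has the character of $y^j$. With $\sigma_i=\fr{js_i}$, the Hodge filtration $\Fil_j\subset H_j$ has the basis $x^k\omega_j$, $0\leq k<3-\sum\sigma_i$, where
$$\omega_j=x^{\sigma_0-1}(1-x)^{\sigma_1-1}(1-zx)^{\sigma_2-1}dx .$$
If $\sum\sigma_i=2$, then $z\partial_z\omega_j=(1-\sigma_2)\frac{zx}{1-zx}\omega_j$ has poles only above $x=1/z$. Taking residues there computes the Kodaira--Spencer pairing:
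\begin{equation}\label{eq:KS}
(\nabla_{z\partial_z}\omega_j,\omega_{-j})=\pm\frac{n}{1-z}.
\end{equation}

Setting $z=0$ in the equation gives a possibly disconnected curve $X_0$. Let $A'$ be the primitive part of its Jacobian. If $s_0+s_1=0$ then $A'=0$. Otherwise $H_1(A',\Q)$ has dimension $1$ over $E$, and the $j$-th eigenspace of holomorphic forms has dimension $h'(js)$. We say that $z$ is \emph{split} for $s$ if $s_0+s_1\neq0$ and $A_z$ is $E$-linearly isogenous to a product $A'\times A''$. The eigenspaces for $A''$ then have dimensions $h''(js)$. This notion is unchanged if $s$ is replaced by $js$ with $j$ prime to $n$.

Let $\ell\nmid n$ be a prime and $W=W(\Fbar)$. The covers are tame, so the family $X_z$ is smooth over $W[z,1/z(1-z)]$. Over $W[[\tau]]$, with $z=\tau^n$, it extends to an admissible cover of a line degenerating into two lines, with coordinates $x$ and $zx$. The primitive characters occur in the homology of the dual graph exactly when $s_0+s_1=0$. In that case $A_z$ acquires a toric part.If $s_0+s_1\neq0$, then $A_z$ extends to an abelian scheme over $W[[\tau]]$. Its cohomology at $\tau=0$ is a direct sum $D^+\oplus D^-$, with Hodge numbers $h'(js)$ and $h''(js)$. For indefinite $js$ put
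$$\theta_j=1-\sigma_0-\sigma_1,$$
a number of sign $\eps(js)$ with $0<|\theta_j|<1$. If $\theta_j>0$, then writing the forms in the two coordinates shows that $\omega_j$ and $z^{\theta_j}\omega_{-j}$ generate $\Fil_j$ and $\Fil_{-j}$ over $W[[\tau]]$. So by \eqref{eq:KS}, for either sign,
\begin{equation}\label{eq:KScusp}
\nabla_{\tau\partial_\tau}:\Fil_j\to H_j/\Fil_j\quad\text{is multiplication by a unit times }\tau^{n|\theta_j|}.
\end{equation}

\section{Background on algebraic values}
We use W\"ustholz's analytic subgroup theorem in the following form \cite[Chapter 9]{HW}. Let $G$ be a semi-abelian variety over $\Qbar$, let $\gamma\in H_1(G,\Q)$, and let $\omega\in H^1_{dR}(G/\Qbar)$ satisfy $\int_\gamma\omega=0$. Then there is a semi-abelian subvariety $G_1\subset G$ with $\gamma\in H_1(G_1,\Q)$ and $\omega|_{G_1}=0$.

The next statement is essentially due to Wolfart \cite{Wolfart}. We include a proof, since we need it for all irreducible parameters and also for the value zero.

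\begin{prop}\label{prop:wolfart}
Let $(a,b,c)\in\Q^3$ be irreducible, with $c\notin\Z_{\leq0}$ and with image $s\in\T$. Every $z$ in the exceptional set is split for $s$.
\end{prop}
\begin{proof}
Euler's integral gives $F=\int_\gamma\omega\big/\int_{\gamma'}\omega'$. Here
$$\omega=x^{b-1}(1-x)^{c-b-1}(1-zx)^{-a}dx$$
is an eigenform of the second kind on $X_z$, and $\omega'$ is the corresponding form on $X_0$. For small $z$, the cycles $\gamma$ and $\gamma'$ lift the Pochhammer loop around $0$ and $1$. In general $\gamma$ is obtained by parallel transport. The denominator is a non-zero algebraic multiple of the beta value $B(b,c-b)\neq0$. By irreducibility the periods of $\omega$ span all solutions of the hypergeometric equation. Hence the class of $\omega$ is non-zero for every $z\neq0,1$, as is the image of $\gamma$ in $H_1(A_z,\Q)$.

Suppose that $F(z)=\kappa\in\Qbar^\times$. If $c\in\Z$, the denominator lies in $\Qbar^\times\pi$. This contradicts the subgroup theorem for $A_z\times\mathbb{G}_m$, whose semi-abelian subvarieties are products. So $c\notin\Z$. Let $G_1$ be the largest abelian subvariety of $A_z\times A'$ on which the class $(\omega,-\kappa\omega')$ vanishes. It is stable under $\mu_n$, because this class is an eigenvector. Its homology contains $(\gamma,\gamma')$, so it surjects onto $A'$. If there were no non-zero $E$-linear map $A'\to A_z$, it would contain $A'$, which is false. Hence $z$ is split.

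Suppose that $F(z)=0$. The same argument on $A_z$ gives a proper $\mu_n$-stable abelian subvariety $G_1$, necessarily with $H_1(G_1,\Q)=E\gamma$. Let $\psi(\gamma)$ be the image in $E$ of $\sum_{g\in\mu_n}(\gamma\cdot g\gamma)g$. By Riemann's relations $\psi(\gamma)\neq0$, and the signs of the imaginary parts of its conjugates determine the CM type of $G_1$. Now $\psi(\gamma)$ is invariant under parallel transport. For small $z$ the covers $X_z$ and $X_0$ are isomorphic above a disc containing the loop, so $\psi(\gamma)=\psi(\gamma')$. Thus $A'\neq0$, and $A'$ has the same CM type as $G_1$.
\end{proof}

Theorem \ref{thm:main} is therefore a consequence of the following.

\begin{theorem}\label{thm:split}
The torsion points $s\in\T$ with all $s_i\neq0$ that admit a split $z\in\Qbar\setminus\{0,1\}$ lie in a finite union of rational lines and points.
\end{theorem}

\section{Rigidity results}\label{sec:rigidity}
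A \emph{torsion coset} is a translate of a closed connected subgroup of $\T$ by a torsion point. Let $\cC$ be a torsion coset on which none of $x_0,\dots,x_3,x_0+x_1$ vanishes identically. Consider those of the seven characters $x_i$ and $x_0+x_k$ ($k=1,2,3$) that do not vanish identically on $\cC$. A point of $\cC$ is \emph{generic} if none of them vanishes there, and a \emph{chamber} is a connected component of the set of generic points. If $\cC$ is a line, an \emph{$i$-wall} is a point of $\cC$ with $x_i=0$.

We use the same words on an affine subspace $\widetilde\cC\subset\R^4$ covering $\cC$. Integer parts are taken coordinatewise, and $e_0,\dots,e_3$ is the standard basis of $\Z^4$.

\begin{prop}\label{prop:rigidity}
There is a constant $n_*$ with the following property. Let $s$ be indefinite of order $n\geq n_*$, and suppose that some $z\in\Qbar\setminus\{0,1\}$ is split for $s$. Then $s$ lies on a torsion coset $\cC$ of positive dimension such that any two generic indefinite points $P,P'\in\widetilde\cC$ obey the following rules.
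\begin{enumerate}
\item[(R1)] If $\fl{P}=\fl{P'}$, then $\eps(P)=\eps(P')$.
\item[(R2)] If $\fl{P}-\fl{P'}=e_i-e_k$ with $i\neq k$, then $\eps(P)=-\eps(P')$.
\item[(R3)] Suppose that $\cC$ is a line, that $P$ lies in a chamber adjacent to an $i$-wall $Q$, and that $P'$ lies on the other side of $Q$, before the next $i$-wall. Then $\eps(P)=-\eps(P')$.
\end{enumerate}
\end{prop}

We will see in Proposition \ref{prop:exclude} that only finitely many cosets can arise here, and that they are all lines.

\begin{proof}[Proof of Theorem \ref{thm:split}]
If $js$ is definite for all $j$ prime to $n$, the monodromy preserves a lattice and a definite form, so it is finite. Then $s$ is on Schwarz's list \cite{Schwarz}, which consists of finitely many lines and points. Otherwise apply Propositions \ref{prop:rigidity} and \ref{prop:exclude} to an indefinite $js$. There are finitely many points of order less than $n_*$, and a rational line has finitely many non-zero integer multiples.
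\end{proof}

The rest of this section proves Proposition \ref{prop:rigidity}. Fix $s$ and $z$ as in its statement, with $n$ large. Exponents written $O(1)$ are absolute.

\subsection{The coset and the prime}
\begin{lemma}\label{lem:dense}
Fix an integer $C\geq1$. If $n$ is large, there are an integer $B\geq\log n$ and a subgroup of $\T$, cut out by at most two independent characters with coefficients at most $B$, with the following property. If $\cC$ is the component of this subgroup containing $s$, then the points $js\in\cC$ with $j$ prime to $n$ are $B^{-C}$-dense in $\cC$.
\end{lemma}
\begin{proof}
Use $x_0,x_1,x_2$ as coordinates. Let $\Gamma(B)\subset\Q^3$ be spanned by the $k\in\Z^3$ with $|k|\leq B$ and $k\cdot s=0$. If it has dimension $3$, then $n\leq6B^3$. Put $B_0=\lceil\log n\rceil$ and $B_{i+1}=B_i^{100C}$. For large $n$ we have $\dim\Gamma(B_3)\leq2$, so $\Gamma(B_i)=\Gamma(B_{i+1})$ for some $i\leq2$. Take $B=B_i$ and $\Gamma=\Gamma(B)$, and cut out the subgroup by a basis of $\Gamma$ consisting of relations of size at most $B$. The order $N$ of $\cC$ in the group of components divides $n$ and is at most $2B^2$.

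We compare the average over the points $js$, with $j\in(\Z/n)^\times$ and $j\equiv1\pmod N$, to the average over $\cC$. The two agree on characters $k\in\Gamma$. Let $k\notin\Gamma$ with $|k|\leq M:=B^{3C}$. The second average of this character is zero. The root of unity $e^{2\pi ik\cdot s}$ has order $m\geq B^{97C}$, and its trace from $\Q(\zeta_m,\zeta_N)$ to $\Q(\zeta_N)$ has absolute value at most $1$. So the first average has absolute value at most $N/\varphi(m)$.

The function $K(x)=\prod_{i=0}^2\cos^{2M}(\pi x_i)$ has non-negative Fourier coefficients with sum $1$, supported on $|k|\leq M$. Its constant term is at least $(2M+1)^{-3}$. For $x\in\cC$, the average of $K(\cdot-x)$ over $\cC$ is at least this constant term. Hence $K(js-x)\geq\frac12(2M+1)^{-3}$ for some $j$, and $js$ is within $O(\sqrt{\log M/M})$ of $x$.
\end{proof}

The chambers of $\widetilde\cC$ are polytopes whose vertices have denominators $B^{O(1)}$. So there is an absolute $C_0$ such that each chamber contains a ball of radius $B^{-C_0}$ on which the characters defining the chambers stay at distance at least $B^{-C_0}$ from zero. We call the points of such balls \emph{central}.

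Choose $N'\leq B^{O(1)}$ that is divisible by $N$ and, if $\cC$ is a line, kills all its walls. Linnik's theorem in quantitative form \cite[Corollary 18.8]{IK} gives $\gg X/(N'^{3/2}\log X)$ primes $\ell\leq X$ with $\ell\equiv-1\pmod{N'}$, once $X$ exceeds a fixed power of $2N'$. As $n$ has at most $2B$ prime factors, we may choose a prime with
$$\ell\nmid n,\qquad \ell\equiv-1\pmod{N'},\qquad B^{C_1}\leq\ell\leq B^{C_2}.$$
Here $C_1$ is an absolute constant, large compared with $C_0$ and with all exponents $O(1)$, and $C_2$ depends only on $C_1$. We take $C=6C_2$ in Lemma \ref{lem:dense}, so that the points $js$ are $\ell^{-6}$-dense in $\cC$.

Multiplication by $-\ell$ maps $\cC$ onto itself, and its fibres are $B^{O(1)}/\ell$-dense. Choosing preimages successively and then approximating by a point $js$, we obtain:
\begin{equation}\label{eq:words}
\parbox{0.82\textwidth}{For any $P_0,\dots,P_3\in\cC$ there is $j\in(\Z/n)^\times$ such that, for $0\leq t\leq3$, the point $(-\ell)^tjs$ lies on $\cC$ within $\ell^{-1/2}$ of $P_t$.}
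\end{equation}
We say that $j$ \emph{follows} $(P_0,\dots,P_3)$. If the $P_t$ are central, then $\eps(\ell^tjs)=(-1)^t\eps(P_t)$.

Since $s\in\cC$, there is an indefinite chamber. Moreover $\eps$ is not constant on the chambers. For otherwise $h'$ and $h''$ would be constant. Say $\fr{x_0}+\fr{x_1}<1$ almost everywhere on $\cC$. If $x_0,x_1$ both vary, the mean of this sum is $1$; if exactly one varies, the sum exceeds $1$ on an open set. So both are constant. The reverse inequality and the pair $x_2,x_3$ are treated alike, and $\cC$ would be a point.

\subsection{Partial Hasse invariants}
Fix a place of $\Qbar$ above $\ell$. Let $\mathcal{O}$ be the ring of integers of a sufficiently large finite extension of $W[1/\ell]$, with $v(\ell)=1$. As $A_z$ has complex multiplication, it extends to an abelian scheme over $\mathcal{O}$. We write $\eps(j)$ for $\eps(js)$, and call $j$ definite or indefinite accordingly. We consider only those orbits of multiplication by $\ell$ on $(\Z/n)^\times$ that contain an indefinite index.

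Over $\mathcal{O}/\ell$ we have Frobenius $\mathrm{Fr}:H_j^{(\ell)}\to H_{\ell j}$, and Verschiebung $\mathrm{Ver}$ in the other direction. Define lines $\Lambda_j\subset H_j$ as follows (compare \cite{TX}). If $j$ is indefinite, $\Lambda_{\ell j}$ is the image of $\mathrm{Fr}$. If $j$ is definite, one of $\mathrm{Fr}$ and $\mathrm{Ver}$ is an isomorphism, and $\Lambda_{\ell j}$ corresponds to $\Lambda_j^{(\ell)}$ under it. For indefinite $j$, let $w_j\in[0,1]$ be the valuation, truncated at $1$, of the partial Hasse invariant
$$\Lambda_j\longrightarrow H_j/\Fil_j .$$

Call an indefinite $j$ a \emph{switch} if the first indefinite index among $\ell j,\ell^2j,\dots$ has the opposite sign. Put
$$\rho(j)=\sum_{t\geq0}\eps(\ell^tj)\,\ell^{-t-1}\in\R .$$
The next lemma is a variant of Gross's calculation for quasi-canonical lifts \cite{Gross}. Its proof follows the usual analysis of canonical subgroups (compare \cite{GK}).

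\begin{lemma}\label{lem:hasse}
On each orbit one of the following holds.
\begin{enumerate}
\item[(i)] We have $w_j=1$ if the indefinite index preceding $j$ is a switch, and $w_j=0$ otherwise.
\item[(ii)] All $w_j$ are less than $1$. Up to factors in $\ell^\Z$, the non-zero $w_j$ are exactly the numbers $|\rho(\ell j)|$, where $j$ runs through the switches of the orbit.
\end{enumerate}
In particular, every non-zero $w_j$ lies in $\ell^\Z\cdot[1-2/\ell,1+2/\ell]$.
\end{lemma}
\begin{proof}
The orbit corresponds to a prime $\lambda\mid\ell$ of $E$. Intersect the $\lambda$-adic Tate module with its two rational summands. This presents $A_z[\lambda^\infty]$ as the quotient of a product $G'\times G''$ by a subgroup $Z$ whose generic fibre is isomorphic to $\mathcal{O}_E/\lambda^m$ and meets both factors trivially. If $m=0$, then $\Lambda_j$ and $\Fil_j$ are each one of the two summands, and (i) follows. Assume $m\geq1$, and put $G_t=(G'\times G'')/Z[\ell^t]$ for $0\leq t\leq m$.

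We use the contravariant Breuil--Kisin modules $\mathfrak{M}_t$ of the $G_t$ over $W[[u]]$. The functor is exact, and the Frobenius pull-back of $\mathfrak{M}_t$ recovers the Dieudonn\'e crystal with its Frobenius and filtration \cite[\S\S2.2, 2.3 and Appendix]{Kisin}. Write $\mathcal{O}/\ell=\Fbar[[u]]/\varpi$, with $v(\varpi)=1$. Then $\mathfrak{M}_t/\ell$ is a sum of free modules $M_j$ of rank two, indexed so that $\phi^*M_j/\varpi$ is the $j$-th de Rham eigenspace. We have maps
$$\Psi_j:\phi^*M_j\to M_{\ell j},$$
given by the linearized Frobenius, divided by $\varpi$ when $\Fil_j$ has rank two. For definite $j$ the map $\Psi_j$ is an isomorphism. For indefinite $j$ it has elementary divisors $(1,\varpi)$, and its kernel modulo $\varpi$ is $\Fil_j$. Up to units, $\phi^*\Psi_j$ reduces to the map $\mathrm{Fr}$ or $\mathrm{Ver}^{-1}$ used to define $\Lambda_{\ell j}$.

A \emph{stable line} is a family of saturated rank one submodules $L_j\subset M_j$ preserved by the $\Psi_j$. Its \emph{degree} at an indefinite $j$ is the valuation of $\phi^*L_j\to L_{\ell j}$, which lies in $[0,1]$. The isogeny $G_t\to G_{t+1}$ gives a \emph{forward} line $\mathfrak{M}_{t+1}/\ell\mathfrak{M}_t$ for $G_t$, and a \emph{backward} line $\ell\mathfrak{M}_t/\ell\mathfrak{M}_{t+1}$ for $G_{t+1}$. Their degrees add up to $1$.

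For $G_0$ the maps $\Psi_j$ are diagonal. The forward line is neither summand, so it has a non-zero finite slope $\xi_j$. We have $v(\xi_{\ell j})=\ell v(\xi_j)-\eps(j)$, and periodicity gives $v(\xi_j)=\rho(j)$. If $\eps(j)=1$, then $\rho(j)>0$, and the generator $(1,\xi_j)$ is sent to a vector with valuations $(1,1+\rho(\ell j))$. The other sign is symmetric. So the backward line of $G_1$ has degrees
$$\delta_j=\max\bigl(0,-\eps(j)\rho(\ell j)\bigr)\leq\frac1{\ell-1}.$$
This is $|\rho(\ell j)|$ at a switch and zero elsewhere.

Suppose now that $1\leq t<m$ and that the backward line $L$ of $G_t$ has degrees $\delta_j\leq1/(\ell-1)$. The forward line $L'$ differs from $L$, as $Z$ is cyclic. Let $\delta'_j$ be its degrees, and let $r_j$ be the valuation of $L_j\wedge L'_j$. Taking determinants gives $r_{\ell j}=\ell r_j$ for definite $j$, and
$$\ell r_j+1=\delta_j+\delta'_j+r_{\ell j}$$
for indefinite $j$. Since $\delta_j'\leq1$, we get $\max r_j\leq(\ell-1)^{-2}$, and hence $\delta_j'>\delta_j$.

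In bases where $\Psi_j=\mathrm{diag}(1,\varpi)$, the degree of a line is the truncated valuation of the first coordinate of a generator of its pull-back. Therefore $\ell r_j=\delta_j$, and so $1-\delta'_j=r_{\ell j}$. If $\ell^gj$ is the next indefinite index after $j$, the backward line of $G_{t+1}$ thus has degree $\ell^{-g}\delta_{\ell^gj}$ at $j$. By induction, the degrees of the backward line $L$ of $G_m$ are as described in (ii).

It remains to see that these degrees are the $w_j$. For indefinite $j$, the image of $\Psi_j$ agrees with $L_{\ell j}$ up to valuation $1-\delta_j$. As $\ell(1-\delta_j)\geq1$, we have $\Lambda_{\ell j}=\phi^*L_{\ell j}$ modulo $\varpi$. This equality persists through definite indices. Finally, for indefinite $j$, the map $\Psi_j$ identifies $H_j/\Fil_j$ with a direct summand of $M_{\ell j}/\varpi$. Hence $w_j=\delta_j$.
\end{proof}

\begin{lemma}\label{lem:four}
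Consider the $w_j$ with $js\in\pm\cC$. If all of them are less than $1$, then they take at least four non-zero values.
\end{lemma}
\begin{proof}
Take central points $P,X$ with $P$ indefinite and $\eps(X)\neq\eps(P)$. For $Y,Y'\in\{P,X\}$, let $j$ follow $(P,P,Y,Y')$. Then $j$ is a switch, so by hypothesis its orbit is in case (ii). The four numbers $\ell|\rho(\ell j)|$ lie in $[1-2/\ell,1+2/\ell]$. They are distinct, having different expansions in base $\ell$ with digits $0,\pm1$. So they are distinct modulo $\ell^\Z$.
\end{proof}

\subsection{The reduction of $z$}
\begin{lemma}\label{lem:good}
The point $z$ does not reduce to $0$, $1$ or $\infty$.
\end{lemma}
\begin{proof}
Suppose that it does. After permuting the four branch points and the coordinates of $\T$, we may assume $\nu:=v(z)>0$. In this proof $\theta_j$ and $\eps^*$ denote the functions of section \ref{sec:av} in the new labelling, while $\eps$ keeps its original meaning. Since $A_z$ has good reduction, $s_0+s_1\neq0$ in the new labelling.

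Fix central points $P,P'$ in one indefinite chamber. If $x_0+x_1$ varies on $\cC$, choose them so that the values of $|1-\fr{x_0}-\fr{x_1}|$ at $P$ and $P'$ have ratio between $1+B^{-O(1)}$ and $2$.

\emph{Case $\nu<1$.} The lines $\Lambda_j$ are defined over $\Fbar[[\tau]]$, and they are horizontal. At $\tau=0$ the cohomology is a direct sum. So the Hasse invariant at $j$ vanishes there exactly when $\eps^*$ takes opposite values at $j$ and at the preceding indefinite index.

In that case choose a basis $f,f'$ of $H_j$, with $f$ generating $\Lambda_j$, such that $f+\beta f'$ generates $\Fil_j$. Thus $\beta$ is the Hasse invariant up to a unit. We may take $f,f'$ to be eigenvectors for the automorphism $\tau\mapsto\zeta_n\tau$ of the family, and then $\beta$ is an eigenfunction. The map \eqref{eq:KScusp} is multiplication by an element of $\tau\partial_\tau\beta+\beta\,\Fbar[[\tau]]$ with the same character as $\beta$. So the order of $\beta$ is at most $n|\theta_j|<n$, and is congruent to it modulo $n$. The two are therefore equal, and $w_j=|\theta_j|\nu<1$.

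If $x_0+x_1$ is constant on $\cC$, then $|\theta_j|$ takes at most two values for $js\in\pm\cC$. This contradicts Lemma \ref{lem:four}. Otherwise let $j$ and $j'$ follow $(P,P,P,P)$ and $(P,P',P,P)$. Then $w_{\ell j}$ and $w_{\ell j'}$ are non-zero, with ratio between $1+B^{-O(1)}$ and $3$. This contradicts the last assertion of Lemma \ref{lem:hasse}.

\emph{Case $\nu\geq1$.} Parallel transport on the open unit $\tau$-disc identifies $H^1_{dR}(A_z)$ with a scalar extension of the isocrystal $D=(D^+\oplus D^-)[1/\ell]$. This identification is compatible with endomorphisms of $A_z$, which act on $D$ through their reductions \cite[\S2]{BO}. The splitting of $A_z$ therefore gives a Frobenius-stable decomposition $D=D'\oplus D''$. For indefinite $j$, the line $\Fil_j$ is spanned by $D'_j$ or $D''_j$, according to $\eps(j)$.

Choose $W$-bases $f_j^\pm$ of $D^\pm_j$. To the line spanned by $f_j^++\xi f_j^-$ attach the number $v(\xi)$. Frobenius $D_j\to D_{\ell j}$ decreases this number by $\eps^*(j)$. We claim that the number attached to $\Fil_j$ is $\theta_j\nu$, provided that
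\begin{equation}\label{eq:digit}
\theta_j\not\equiv0,\pm1,\dots,\pm B\pmod\ell .
\end{equation}

Say $\theta_j>0$; otherwise interchange $f_j^+$ and $f_j^-$. The coordinates of $\omega_j$ in the horizontal basis solve a hypergeometric equation with exponent difference $\theta_j$ at $0$. They are independent eigenfunctions for $\tau\mapsto\zeta_n\tau$. Since $\xi$ vanishes at $\tau=0$, we get $\xi=\kappa z^{\theta_j}Y_+(z)/Y_-(z)$, with $\kappa$ constant. Here $Y_\pm$ is a hypergeometric series with upper parameters in $\Z_\ell$ and lower parameter $1\pm\theta_j$. By \eqref{eq:KScusp}, $\kappa\theta_j$ is a unit, and so is $\kappa$.

The $k$-th coefficient of $Y_\pm$ has valuation at least $-v((1\pm\theta_j)_k)$. For $k\leq B$ this bound is $0$, by \eqref{eq:digit}. For $k>B\geq\log n$, counting the factors divisible by each power of $\ell$ gives
$$v((1\pm\theta_j)_k)\leq\frac{k}{\ell-1}+\frac{\log(n(k+1))}{\log\ell}<k .$$
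As $\nu\geq1$, both $Y_\pm(z)$ are units. This proves the claim.

Like $\eps$, the function $\eps^*$ is not constant. Choose a central $X$ with $\eps^*(X)\neq\eps^*(P)$. Let $i$ follow $(P,P,X,P')$ and put $j=-\ell i$. Condition \eqref{eq:digit} holds for $j$ and $\ell^2j$. Indeed, $\fr{\ell x}\equiv-\fl{\ell\fr{x}}\pmod\ell$ for $x\in\frac1n\Z/\Z$, and $x_0+x_1$ is far from zero at $P$ and at $X$. As $\eps(j)=\eps(\ell^2j)$, the square of Frobenius carries the line spanning $\Fil_j$ to the line spanning $\Fil_{\ell^2j}$. Hence
$$(\theta_{\ell^2j}-\theta_j)\,\nu=\eps^*(X)-\eps^*(P)\neq0 .$$
If $x_0+x_1$ is constant on $\cC$, the left side is zero. Otherwise, interchanging $P$ and $P'$ changes the sign of the left side and not of the right. Both are absurd.
\end{proof}

Let $\bar z\in\Fbar\setminus\{0,1\}$ be the reduction of $z$. Let $d\in\{0,\dots,\ell-1\}^4$ have coordinate sum $2\ell-2$. We call $d$ \emph{exact} if
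$$\eta_d=x^{-d_0-1}(1-x)^{-d_1-1}(1-\bar zx)^{-d_2-1}dx$$
is an exact differential of $\Fbar(x)$.

\begin{lemma}\label{lem:pattern}
Let $j$ and $\ell j$ be indefinite, and put $d_i=\fl{\ell\fr{js_i}}$. Then $d$ is exact if and only if $\eps(js)=\eps(-\ell js)$.
\end{lemma}
\begin{proof}
The Hasse invariants are defined over $\Fbar[z,1/z(1-z)]$. Their zeros are simple by Igusa's argument: $\Lambda_j$ is horizontal, and \eqref{eq:KS} is a unit. So every non-zero $w_j$ equals $\min(1,v(z-[\bar z]))$. By Lemma \ref{lem:four} this number is $1$. Case (ii) of Lemma \ref{lem:hasse} can then occur only on an orbit without switches, where it agrees with (i). Thus (i) holds on every orbit.

The Hasse invariant at $-\ell j$ is the Frobenius map between the eigenspaces of $H^1(X_{\bar z},\mathcal{O}_{X_{\bar z}})$ indexed by $-j$ and $-\ell j$. It is dual to the Cartier operator on $\omega_{\ell j}$. So $\omega_{\ell j}$ is killed by the Cartier operator exactly when $\eps(j)\neq\eps(\ell j)$. Finally $\fr{\ell js_i}=\ell\fr{js_i}-d_i$, so $\omega_{\ell j}$ is an $\ell$-th power times $\eta_d$.
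\end{proof}

\begin{lemma}\label{lem:exact}
If some $d_i$ is $0$ or $\ell-1$, then $d$ is not exact. Two vectors differing by $e_i-e_k$, with $i\neq k$, are not both exact.
\end{lemma}
\begin{proof}
Exactness depends only on the divisor of $\eta_d$ modulo $\ell$. This divisor has multiplicity $-d_i-1$ modulo $\ell$ at the $i$-th branch point, including at infinity. So we may permute the indices, changing $\bar z$ accordingly. Put $\alpha=\ell-1-d_1$, $\beta=\ell-1-d_2$ and
$$p(x)=(1-x)^\alpha(1-\bar zx)^\beta=\sum p_kx^k .$$
This polynomial has degree $\Delta=d_0+d_3$, and $d$ is exact if and only if $p_{d_0}=0$. That fails if $d_0=0$ or $\alpha=0$, which proves the first assertion.

Suppose that $d$ and $d+e_0-e_3$ are exact, so that $p_{d_0}=p_{d_0+1}=0$. The recurrence
$$(k+1)p_{k+1}+(\alpha+\beta\bar z-(1+\bar z)k)p_k=\bar z(\Delta-k+1)p_{k-1}$$
gives $p_k=0$ for $\Delta-\ell<k<\ell$. As $p_0=1$, we have $\Delta\geq\ell$ and $p=q_1+x^\ell q_2$ with $\deg q_i\leq\Delta-\ell<\alpha$. Now $p\equiv q_1+q_2$ modulo $(1-x)^\ell$, and $(1-x)^\alpha$ divides $p$. Hence $q_1+q_2=0$. Then $(1-x)^\ell$ divides $p$, which is false.
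\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigidity}]
We may move $P$ and $P'$ to central points of their chambers. For (R1) and (R2), let $R\in(0,1)^4$ represent the image of $P$. There are $e\in\Z^4$ and vectors $u,u'$ parallel to $\cC$, of size $B^{O(1)}/\ell$, with
$$-\ell(R+u)=P+e,\qquad-\ell(R+u')=P'+e .$$
The points $R+u$ and $R+u'$ have sign $\eps(P)$. Approximate them within $\ell^{-6}$ by points $js$, and apply Lemma \ref{lem:pattern}. We find that $d=\fl{-P-e}$ is exact, and that $d'=\fl{-P'-e}$ is exact if and only if $\eps(P')=\eps(P)$. In (R1) we have $d=d'$. In (R2), Lemma \ref{lem:exact} shows that $d'$ is not exact.

For (R3), the point $R=Q-(P'-Q)/\ell$ lies in the chamber of $P$. The wall $Q$ is fixed by $-\ell$ in $\cC$, so $-\ell R=P'$ there. The $i$-th coordinate of $R$ is within $1/\ell$ of an integer. Approximating $R$ by a point $js$, we get $d_i\in\{0,\ell-1\}$. So $d$ is not exact, and $\eps(P')\neq\eps(P)$.
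\end{proof}

\section{Excluding torsion cosets}\label{sec:excluding}
\begin{prop}\label{prop:exclude}
Only finitely many torsion cosets of positive dimension contain an indefinite point and obey \textup{(R1)--(R3)}. All of them are lines.
\end{prop}

Let $\cC$ be such a coset. We regard $a=-x_2$, $b=x_0$ and $c=x_0+x_1$ as functions on $\cC$ with values in $\R/\Z$. Say that $a$ is \emph{low} if $\fr a<\fr c$ and \emph{high} if $\fr a>\fr c$, and similarly for $b$. We refer to this as the \emph{state} of the letter. Then $\eps=1$ where both are low, $\eps=-1$ where both are high, and $\eps=0$ elsewhere. The rules are preserved by the symmetries $a\leftrightarrow b$ and $b\leftrightarrow c-b$.

If $c$ is not constant, then
\begin{equation}\label{eq:cwall}
a=0\text{ or }b=0\text{ at every zero of }c .
\end{equation}
Indeed, at any other zero no $x_i$ vanishes and $\eps$ changes sign, contrary to (R1).

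\subsection{Cosets of higher dimension}
By (R2), applied to $P$ and $P+e_i-e_k$, no vector $e_i-e_k$ is parallel to $\cC$. This excludes $\cC=\T$, and also a two-dimensional coset on which $c$ is constant. On any other two-dimensional coset, $c$ vanishes along a line. By \eqref{eq:cwall}, $a$ or $b$ vanishes on this line, which is then parallel to $e_0-e_1$ or $e_2-e_3$. So $\cC$ is a line.

\subsection{Two constraints on lines}
Parametrize $\cC$ by $\R/\Z$, with primitive direction $(m_0,\dots,m_3)\in\Z^4$. Put
$$r=m_0+m_1,\qquad M_b=\max(|m_0|,|m_1|),\qquad M_a=\max(|m_2|,|m_3|).$$
A wall is \emph{simple} if only one $x_i$ vanishes there. Away from the zeros of $c$, crossing a $0$- or $1$-wall changes the state of $b$, and crossing a $2$- or $3$-wall changes the state of $a$. At an $i$-wall, the direction of the change depends only on the sign of $m_i$.

\begin{lemma}\label{lem:simple}
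Let $i\in\{2,3\}$, and let $I$ be the interval between two consecutive $i$-walls, both simple. Then $b$ has different states at the two ends. If $I$ is definite near one end, then it contains no indefinite point.
\end{lemma}
\begin{proof}
The states of $a$ just inside the two ends are different. Suppose that $b$ has the same state at both ends. Then one end is indefinite on the outside and the other on the inside, with the same sign. This contradicts (R3). So the states of $b$ differ. If one end is definite on the inside, then so is the other. The two chambers just outside $I$ are then indefinite of opposite signs, and (R3) excludes both signs from $I$.
\end{proof}

By symmetry assume $M_a\leq M_b$. We claim that $M_b\leq20M_a$. If not, then $m_0$ and $m_1$ have opposite signs and absolute values at least $0.9M_b$, since $|r|\leq2M_a$. There are at most $4M_a$ points of $\cC$ where $x_2$, $x_3$ or $c$ vanishes, so some interval of length $5/M_b$ in $\widetilde\cC$ avoids them. On it the state of $a$ is constant, and the $0$- and $1$-walls alternate. We find two indefinite points of the same sign, separated by one $0$-wall and one $1$-wall. This contradicts (R2).

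\subsection{First case: $c$ varies slowly}
Suppose that $|r|\leq M_a/1000$. If $r=0$ and $M_a=M_b$, then all $|m_i|=1$. Take a wall adjacent to an indefinite chamber. The interval in (R3) is then a full period and contains a copy of this chamber, which is impossible.

In the remaining cases we claim that there is a stretch of $\widetilde\cC$ of length $100/M_a$ on which $c\neq0$, and on which every interval between consecutive $i$-walls, for $i=2$ or $3$, contains an indefinite point. Such an interval contains a complete high phase and a complete low phase of $a$.
\begin{itemize}
\item If $r=0$, the longer phase of $a$ lasts at least $1/(2M_a)$. The opposite phase of $b$ lasts at most $1/(2M_b)$, which is shorter.
\item If $r\neq0$, take a stretch on which $0.1<\fr c<0.2$. There a high phase of $a$ lasts at least $0.8/M_a$, and a low phase of $b$ lasts at most $0.3/M_b$.
\end{itemize}
This proves the claim.

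A simple wall has a definite side. So by Lemma \ref{lem:simple}, for $i=2$ or $3$, no three consecutive $i$-walls in the stretch are all simple. A non-simple one is also a $0$- or $1$-wall, as $c\neq0$. Among nine consecutive $i$-walls, two are therefore $k$-walls for the same $k=k(i)\in\{0,1\}$. If they are $\beta_i$ steps apart, then $\alpha_i=\beta_im_k/m_i$ is an integer, and on all of $\cC$ we have
$$\alpha_ix_i=\beta_ix_{k(i)},\qquad1\leq\beta_i\leq8,\quad1\leq|\alpha_i|\leq200 .$$

If the relations for $i=2$ and $i=3$ are independent on $\T$, they leave finitely many possibilities for $\cC$. If they are dependent, then $k(2)\neq k(3)$ and $\alpha_2=-\beta_2$. So $x_2+x_{k(2)}$ is constant, hence zero, and $a=b$ or $a=c-b$. Then $a$ and $b$ always have the same state. Every chamber is indefinite, and both signs occur between consecutive $2$-walls in the stretch. This contradicts (R3).

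\subsection{Second case: $c$ varies quickly}
Suppose that $|r|>M_a/1000$, so that all $|m_i|\leq20000|r|$. We no longer assume $M_a\leq M_b$, and we orient $\cC$ so that $r>0$. The zeros of $c$ form a coset of a cyclic group of order $r$. Those with $a=0$ form a coset of a subgroup, or the empty set, and likewise those with $b=0$. By \eqref{eq:cwall} these two sets cover all the zeros. So either both have index two, or one of them is everything.

If both have index two, then $r$ divides every $2m_i$, so $r=2$. Moreover $\cC$ passes through a $2$-torsion point. This leaves finitely many lines.

Otherwise, by symmetry, $b=tc$ on $\cC$ for a bounded integer $t\neq0,1$. Replacing $b$ by $c-b$ if necessary, we may assume $t\geq2$. Now $m_2$ is prime to $r$, so $a$ vanishes at no more than one zero of $c$. Every other zero is a $1$-wall, and $\eps=1$ just before it. By (R3), the sign $1$ does not recur until $\fr c$ reaches $1/(t-1)$.

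Fix $c_0$ with $1/t<c_0<1/(t-1)$. At the $r$ points where $\fr c=c_0$, the letter $b$ is low, and the values of $a$ form a coset of $\frac1r\Z/\Z$. At most one of these values can lie in $(0,c_0)$. Hence $r\leq2/c_0<2t$, and the direction of $\cC$ is bounded.

Finally $m_2$ and $m_3$ are coprime, so $m_i$ is odd for some $i\in\{2,3\}$. If all $i$-walls were simple, then by Lemma \ref{lem:simple} the state of $b$ would alternate around a cycle of odd length. So some $i$-wall is not simple. There we have $t(t-1)c=0$ and $a\in\{0,c\}$. Thus $\cC$ passes through a torsion point of bounded order, and Proposition \ref{prop:exclude} follows. \qed

\section{Examples}
The rules are easy to test on a given rational line. A line that contains an indefinite point, and none of whose non-zero multiples obeys the rules, has only finitely many irreducible points with non-empty exceptional set. In fact only multiples by integers prime to the order of the line modulo its direction need be tested, since only these occur in the proof of Theorem \ref{thm:split}.

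\begin{example}[One varying parameter]
Fix $b,c\in\Q$ with $b,c,c-b\notin\Z$, and let $a$ vary. The line and its conjugates are parallel to $e_2-e_3$, so (R2) fails. Hence $F(a,b;c;z)$ is transcendental at every algebraic $z\neq0,1$, once the denominator of $a$ is large.
\end{example}

\begin{example}[Hecke triangle groups]
On the line $a=b$, $c=\frac12$, all $|m_i|$ equal $1$ and every chamber is indefinite. So (R3) fails, and $F(a,a;\frac12;z)$ has empty exceptional set once the denominator of $a$ is large. Some restriction on the denominator is needed. For $a=\frac1{12}$, Pfaff's transformation turns \eqref{eq:BW} into an algebraic value of this function.
\end{example}

\begin{example}[The line of \eqref{eq:strange}]
Take $b=-2a$ and $c=\frac23$. The indefinite points are those with $\frac16<\fr a<\frac12$, and they have sign $1$. The endpoints are a $1$-wall and a $0$-wall. The intervals of length $\frac12$ beyond them are definite, in agreement with (R3).

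The pattern of Lemma \ref{lem:pattern} is already visible at $\ell=5$. For $a$ near $0.33$, both $s$ and $-5s$ have sign $1$, and $d=(1,1,3,3)$. This vector is exact when the coefficient of $x$ in $(1-x)^3(1-\bar zx)$ vanishes, that is, when $\bar z=-3$. Indeed $\frac89\equiv-3\pmod5$.
\end{example}

\end{document}
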